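# Well–Posed Boundary Value Problems of Any Type can be Solved in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract:** Schaback proved that every well–posed linear problem has uniformly stable and convergent discretizations, and he left open what it costs to solve them. This paper shows that, for a large class of boundary value problems, well–posedness also implies almost linear cost. Consider a linear system of partial differential equations on a Lipschitz domain. Assume that its a–priori $L_2$ estimate loses at most one derivative, and that its principal coefficients have bounded variation in a sense that admits all piecewise Lipschitz functions. Then a uniformly stable least–squares discretization with $M$ unknowns, of any prescribed order, can be solved in $M^{1+o(1)}$ arithmetic operations. Ellipticity, symmetry, positivity and causality are not needed. The same cost is reached for nonlinear first–order problems near a solution of finite smoothness with a well–posed linearization. Both results rest on a new algorithm for arbitrary least–squares systems on grids. Up to a subpolynomial factor, its cost is the number of unknowns plus the condition number times the *variation* of the matrix entries.

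## 1 Introduction and Summary

We study boundary value problems
$$
Lu=f_\Omega\ \text{ in }\Omega\subset\mathbb R^d,\qquad Bu=f_\Gamma\ \text{ on }\Gamma=\partial\Omega \tag{1}
$$
whose only known structural property is that the *data* $Du=(Lu,Bu)$ control $u$. Schaback [18] showed that such a *well–posedness inequality* always leads to uniformly stable discretizations. One fixes a *trial space*, applies enough *tests*, and minimizes the residual. The error is then governed by what he calls *Trial Space Data Approximation*, the approximation of the given data by data of trial functions. He named the connection of this theory with computational efficiency as a major challenge.

For data norms of $L_2$ type, the number of tests is no longer an obstacle. It is known that $\mathcal O(M)$ tests suffice for $M$ trial functions [14]. The difficulty is to solve the resulting system. A first–order problem gives a sparse matrix with condition number $\mathcal O(M^{1/d})$. The standard bounds are then $M^{1+1/d}$ operations per digit for conjugate gradients and $M^{3-3/d}$ for nested dissection [9].

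The known proofs of almost linear cost need more than well–posedness. They use ellipticity [4, 23], diagonal dominance [21], or a direction in which one can march. Beyond these classes there are effective methods, such as sweeping preconditioners [6] and algebraic multigrid for least squares [20], but we know of no general bound of this quality. We shall prove that
$$
M\exp\big(C\sqrt{\log M\,\log\log M}\,\big)=M^{1+o(1)} \tag{2}
$$
operations suffice, whatever the type of the equation is.

Section 2 fixes the hypotheses and reduces equations of higher order to first order. Section 3 describes the discretization and states the main theorem. Section 4 derives it from a purely algebraic result on matrices of small *variation*, which is proven in Sections 5 to 7.

The idea is the following. On a grid with $n$ points per direction, a least–squares problem can be written as a skew–Hermitian system with a positive *shift* $\sigma\approx1/n$. We solve it recursively by systems with larger and larger shifts, and the level with shift $\sigma$ is visited about $\sigma n$ times. This level tolerates coefficient errors of size $\sigma$, so Lipschitz coefficients may be frozen on cubes of side about $\sigma n$. The faces of these cubes form a *skeleton* of about $M/(\sigma n)$ points. We show that the whole iteration can be carried out on the skeleton, and thus every level costs about $M$ operations.

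Several ingredients are known.

- Shifted preconditioners were studied in [7].
- Convergent Born series around one damped homogeneous background, and their extension to arbitrary systems by skew–Hermitian augmentation, are in [16, 22]. These are one–level methods on the full grid.
- Our discrete Green formula is that of difference potentials [17].
- For constant coefficients, work is reduced to boundaries or defects in [1, 10].
- The summation in Section 5 follows the idea of the fast multipole method [12].

The new step is to couple the shifts to adaptively frozen coefficients, and to run the resulting recursion on skeletons without assuming any off–diagonal low–rank structure.

Section 8 treats nonlinear problems by collocation. The stability theory of such methods is due to Böhmer and Schaback [3], and we add the cost bound. It matters there that the linear theory allows Lipschitz coefficients, because linearizations are only as smooth as the solution permits. Section 9 contains examples.

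The main results are these.

1. Well–posed linear problems in the sense of Section 2 have uniformly stable discretizations of any order that can be solved at the cost (2).
2. For solutions in $H^s$ and errors in the graph norm, the resulting exponent of cost versus accuracy is the best possible.
3. Nonlinear first–order problems with a well–posed linearization can be solved locally at the cost (2).
4. A least–squares system on a grid, with $M$ unknowns, condition number $\kappa$ and variation $\operatorname{Var}(A)$, can be solved in $M+\kappa\operatorname{Var}(A)$ operations up to a subpolynomial factor. The standard bound for Krylov methods is $\kappa M$.

These results have limits. Unlike [18], we use $L_2$ norms and specific trial spaces, and the bound (2) needs an estimate that loses at most one derivative. Some restriction must be expected, since Maxwell problems in suitably designed media encode general sparse linear systems [2]. We count arithmetic operations, comparisons and square roots in exact arithmetic. The constants are large, and we make no claim about performance at practical problem sizes.

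## 2 Problems, Coefficients, and Well–Posedness

Let $d\ge2$, and let $\Omega$ be a Lipschitz domain with closure in $(0,1)^d$. Functions may be vector–valued, and real or complex. The $L_2$ norms are written $\|\cdot\|_\Omega$ and $\|\cdot\|_\Gamma$. We consider (1) with
$$
Lu=a_0u+\sum_{j=1}^d a_j\partial_ju,\qquad Bu=\beta\,u|_\Gamma ,
$$
where $a_0,\dots,a_d$ and $\beta$ are bounded measurable matrices. They may be rectangular, so overdetermined systems are allowed.

**Definition 2.1.** The problem is *well–posed* if
$$
\|u\|_\Omega^2\le C_0^2\big(\|Lu\|_\Omega^2+\|Bu\|_\Gamma\|u\|_\Gamma\big)\quad\text{for all }u\in H^1(\Omega). \tag{3}
$$

This is the form that energy estimates take. Since $\beta$ is bounded, it follows from the more familiar inequality $\|u\|_\Omega\le C(\|Lu\|_\Omega+\|Bu\|_\Gamma)$.

**Definition 2.2.** A bounded function $a$ on $\Omega$ is *admissible* if the sums
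$$
r^{d-1}\sum_{\omega}\operatorname{osc}_{\omega\cap\Omega}a \tag{4}
$$
are bounded for $r=1,\frac12,\frac14,\dots$. Here $\omega$ runs through the dyadic cubes of side $r$, and $\operatorname{osc}$ is the essential oscillation.

This is bounded variation in the sense of the averaged modulus of smoothness [19]. It holds for functions that are Lipschitz on each of finitely many Lipschitz subdomains. By the inequalities of Morrey and Hölder, it also holds for $W^{1,q}(\Omega)$ with $q>d$. We shall require it only of $a_1,\dots,a_d$.

To include higher orders, we use a result of Costabel and McIntosh [5, Section 4]. On a bounded Lipschitz domain there are linear operators $\mathcal R,\mathcal S$ such that, for each integer $j\ge0$ and each vector field $r$ with $r,\operatorname{curl}r\in H^j$,
$$
\begin{gathered}
r=\nabla\mathcal Rr+\mathcal Sr,\\
\|\mathcal Rr\|_{H^{j+1}}\le C\|r\|_{H^j},\qquad 
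\|\mathcal Sr\|_{H^{j+1}}\le C\big(\|r\|_{H^j}+\|\operatorname{curl}r\|_{H^j}\big).
\end{gathered}\tag{5}
$$
Here $\operatorname{curl}r=(\partial_ir_l-\partial_lr_i)_{i<l}$.

**Lemma 2.3.** Let $L$ have order $\mu\ge2$ and $B$ order at most $\mu-1$, both with bounded coefficients, and assume
$$
\|u\|_{H^{\mu-1}}\le C\big(\|Lu\|_\Omega+\|Bu\|_\Gamma\big)\quad\text{for all }u\in H^\mu(\Omega). \tag{6}
$$
Then (1) can be rewritten as a well–posed first–order system for $u$ and its derivatives up to order $\mu-1$. Its principal coefficients are constants or principal coefficients of $L$.

**Proof:** It suffices to lower $\mu$ by one while keeping (6). Introduce an unknown $w$ for $\nabla u$. In $L$ and $B$, express each derivative of $u$ of positive order through $w$. This gives operators $\tilde L,\tilde B$ of orders at most $\mu-1$ and $\mu-2$. Add the equations
$$
\partial^\alpha(\nabla u-w)=0,\qquad \partial^\alpha\operatorname{curl}w=0,\qquad|\alpha|\le\mu-2 .
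$$
Let $(u,w)\in H^{\mu-1}$ be arbitrary, and let $E$ be the sum of the $L_2$ norms of all its data in the new system. Apply (5) to $r=\nabla u-w$. Then $\psi=\mathcal Rr$ and $z=\mathcal Sr$ have $H^{\mu-1}$ norms at most $CE$.

The function $\varphi=u-\psi$ satisfies $\nabla\varphi=w+z$ and thus lies in $H^\mu$. We have $L\varphi=\tilde L(u,w)+\tilde L(-\psi,z)$, and likewise for $B$. By the trace theorem, $\|L\varphi\|_\Omega+\|B\varphi\|_\Gamma\le CE$. Now (6) bounds $\varphi$ in $H^{\mu-1}$, and hence $\|(u,w)\|_{H^{\mu-2}}\le CE$. ∎

From here on, $L$ has first order.

## 3 Trial Spaces and Tests

Let $n$ be a large power of two, $h=1/n$, and $X=\{0,\dots,n-1\}^d$. The *cells* are $\omega_x=h(x+[0,1)^d)$ for $x\in X$. A cell, or its index, is *inner* if the cell lies in $\Omega$. It is *regular* if it is inner together with all its $3^d-1$ neighbors.

We use a partition of unity space [15, 13], which needs no mesh of $\Omega$. Let $\chi$ be the piecewise linear function that is $1$ on $[\frac14,\frac34]$ and falls to $0$ at $-\frac14$ and $\frac54$. The functions $\chi_x(\xi)=\prod_j\chi(\xi_j/h-x_j)$ sum to one. By the cone condition, each $x$ whose $\chi_x$ has support meeting $\overline\Omega$ can be assigned an inner index $\hat x$ with $|\hat x-x|\le C$. We take $\hat x=x$ for inner $x$. For a fixed degree $p$, the trial space $U_M$ consists of the functions
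$$
v=\sum_x\chi_x\,v_{\hat x},
$$
with one polynomial $v_y$ of degree at most $p$ for each inner $y$. Its dimension $M$ is of order $n^d$.

Let $c$ collect the coefficients of the $v_y$ in the bases $h^{-d/2}(\xi/h-y)^\alpha$. Norms of vectors are Euclidean. Since $v=v_y$ on the central part of an inner cell $\omega_y$, scaling gives
$$
\begin{gathered}
C^{-1}\|c\|\le\|v\|_\Omega\le C\|c\|,\\
h\|\nabla v\|_\Omega+h^{1/2}\|v\|_\Gamma+h^{d/2}\big(\|v\|_\infty+h\|\nabla v\|_\infty\big)\le C\|c\|.
\end{gathered}\tag{7}
$$
For integers $1\le s\le p+1$ and $u\in H^s(\Omega)$, there is $v\in U_M$ with
$$
\|u-v\|_\Omega+h\|\nabla(u-v)\|_\Omega+h^{1/2}\|u-v\|_\Gamma\le Ch^s\|u\|_{H^s}. \tag{8}
$$
To see this, extend $u$ and choose $v_y$ by the Bramble–Hilbert lemma on a ball of radius $Ch$ around $\omega_y$. Then use $u-v=\sum\chi_x(u-v_{\hat x})$ and the trace inequality $\|w\|_\Gamma^2\le C\|w\|_\Omega\|w\|_{H^1}$.

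The *data space* is $V=L_2(\Omega)\times L_2(\Gamma)$ with
$$
\|f\|_V^2=\|f_\Omega\|_\Omega^2+h^{-1}\|f_\Gamma\|_\Gamma^2 .
$$
By (3) and (7), trial functions satisfy $\|v\|_\Omega^2\le C(\|Dv\|_V^2+\|Dv\|_V\|v\|_\Omega)$. Therefore
$$
\|v\|_\Omega\le C\|Dv\|_V\quad\text{for all }v\in U_M. \tag{9}
$$

Testing is done cell by cell. Only boundedly many basis functions are nonzero on a cell. We restrict their data to the cell and orthonormalize them in $V$ by the Gram–Schmidt process. On a regular cell, we start this process with the translate of one fixed orthonormal basis of the piecewise polynomials of degree $p+d$ on the $4^d$ congruent subcubes.

The inner products with all resulting elements define a *restriction* $R_N:V\to\mathbb C^N$ with $N\le CM$. These elements are orthonormal and their span contains $D(U_M)$. Hence $\|R_NDv\|=\|Dv\|_V$ on $U_M$, and minimizing $\|R_N(Dv-f)\|$ is equivalent to minimizing $\|Dv-f\|_V$. The *discretized problem* consists of the $\mathcal O(M)$ nonzero entries of the matrix of $R_ND$ and of the vector $R_Nf$. These local integrals are the input of the algorithm.

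We can now state the main result for linear problems. Its proof occupies the next four sections.

**Theorem 3.1.** Let (1) be well–posed, with admissible $a_1,\dots,a_d$. Then the discretization above has $N\le CM$ tests and is uniformly stable:
$$
\|v\|_\Omega\le C\|R_NDv\|\quad\text{for all }v\in U_M .
$$
For any $f\in V$, a deterministic algorithm with the operation count (2) finds $\tilde u\in U_M$ with
$$
\|D\tilde u-f\|_V\le\min_{v\in U_M}\|Dv-f\|_V+h^{p+1}\|f\|_V. \tag{10}
$$
If $f=Du^*$ with $u^*\in H^s(\Omega)$ for an integer $1\le s\le p+1$, then
$$
\|u^*-\tilde u\|_\Omega+\|D(u^*-\tilde u)\|_V\le Ch^{s-1}\|u^*\|_{H^s}. \tag{11}
$$

No other discretization can have a better exponent, in the following sense.

**Corollary 3.2.** Assume in addition that $s\ge2$, and that $a_1,\dots,a_d$ are continuous and not all zero at some point of $\Omega$. Consider the recovery of all $u^*$ in the unit ball of $H^s$, with accuracy $\varepsilon$ in the graph norm $\|u\|_\Omega+\|Lu\|_\Omega$. This is possible with $\varepsilon^{-d/(s-1)-o(1)}$ linear tests and operations. Every deterministic method needs at least $c\,\varepsilon^{-d/(s-1)}$ linear tests, for some $c>0$.

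**Proof:** The upper bound follows from (11). For the lower bound, take a vector $e$ with $a_je\ne0$ at that point, for some $j\geq 1$. In a small fixed neighborhood, place $N+1$ disjoint smooth radial bumps of radius $r\approx N^{-1/d}$, multiplied by $e$.

The first derivatives of a radial bump are mutually orthogonal. For large $N$, the span of the bumps therefore satisfies $\|Lu\|_\Omega\ge cr^{-1}\|u\|_\Omega$ and $\|u\|_{H^s}\le Cr^{-s}\|u\|_\Omega$. The $N$ tests that a method applies to zero data vanish on some $u$ in this span with $\|u\|_{H^s}=1$. The method cannot distinguish $u$ from $-u$, so its error is at least $c'r^{s-1}$. ∎

## 4 Stencil Matrices and their Variation

Fix $m,\rho\ge1$. A *stencil matrix* $A$ on $X$ has blocks $A(x,y)\in\mathbb C^{m\times m}$ that vanish for $|x-y|_\infty>\rho$. Its spectral norm is at most
$$
\|A\|_*:=\sum_{|\gamma|_\infty\le\rho}\ \max_x\|A(x,x+\gamma)\| .
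$$
*Dyadic cubes* $Q\subseteq X$ arise from $X$ by repeated splitting into $2^d$ equal parts. We write $b_Q$ for the number of points along an edge of $Q$.

**Definition 4.1.** The *oscillation* of $A$ on $Q$ is
$$
\operatorname{osc}_QA=\max\big\{\|A(x,y)-A(x',y')\|\;:\;x,y,x',y'\in Q,\ y-x=y'-x'\big\}.
$$
We call $A$ *constant on* $Q$ if this is zero. The *variation* of $A$ is
$$
\operatorname{Var}(A)=n^{d-1}+\sum_{Q\text{ dyadic}}b_Q^{d-1}\operatorname{osc}_QA .
$$

The next theorem contains no differential equation. In it, and in Sections 5 to 7, constants depend only on $d$, $m$ and $\rho$.

**Theorem 4.2.** Let $\kappa\ge1$, and let $A$ be a stencil matrix with $\|A\|_*\le1$ whose nonzero singular values are at least $1/\kappa$. Let $0<\varepsilon<1$ and $\ell=\log(16n\kappa/\varepsilon)$. Given $A$, $\kappa$, $\varepsilon$ and a vector $f$, a deterministic algorithm finds $c$ with $\|c-A^+f\|\le\varepsilon\|f\|$ in
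$$
\big(n^d+\kappa\operatorname{Var}(A)\big)\exp\big(C\sqrt{\ell\log\ell}\,\big)
$$
operations. Here $A^+$ is the pseudoinverse.

We first show that this suffices.

**Proof of Theorem 3.1:** Stability follows from (9). Let $A$ be the matrix of $hR_ND$. Attach each test to its cell and each basis function to its inner index, and pad with zeros. Then $A$ is a stencil matrix, with $m$ and $\rho$ independent of $h$. By (7) we have $\|A\|_*\le C$, and by (9) the nonzero singular values are at least $h/C$.

To estimate the variation, we distinguish three kinds of dyadic cubes $Q$.

1. All cells of $Q$ are regular. Let $\omega$ be their union. If the coefficients were constant on $\omega$, the data of the basis functions would be piecewise polynomials there. The rows of the fixed tests would be translation invariant, and all further tests would give zero, being orthogonal to these polynomials. Comparing with constant coefficients in this way, and using (7), we get
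$$
\operatorname{osc}_QA\le C\Big(\operatorname{osc}_\omega(ha_0)+\sum_{j=1}^d\operatorname{osc}_\omega a_j\Big).
$$
2. No cell of $Q$ meets $\overline\Omega$. Then $\operatorname{osc}_QA=0$.
3. All other cubes come within distance $Ch$ of $\Gamma$. At most $C(n/b)^{d-1}$ of them have $b_Q=b$, and they have $\operatorname{osc}_QA\le C$.

For $r\ge h$, the sums (4) of $ha_0$ are at most $2\|a_0\|_\infty$. Thus each edge length contributes at most $Cn^{d-1}$, and
$$
\operatorname{Var}(A)\le Cn^{d-1}\log n. \tag{12}
$$
After scaling $A$ by a constant, Theorem 4.2 applies with $\kappa=Cn$ and with $\varepsilon$ a sufficiently high fixed power of $h$. This gives (10) at the cost (2).

Finally, let $f=Du^*$ and take $v$ from (8). Then $\|D(u^*-v)\|_V\le Ch^{s-1}\|u^*\|_{H^s}$. Since $\|f\|_V\le Ch^{-1}\|u^*\|_{H^1}$, (10) gives the same bound for $\|D(u^*-\tilde u)\|_V$. Applying (9) to $\tilde u-v$ completes the proof of (11). ∎

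For later use, note that $a_0$ entered only through $\|ha_0\|_\infty$ and through the sums (4) of $ha_0$ for $r\ge h$.

The argument also applies to less regular coefficients. If $a_1,\dots,a_d$ are Hölder continuous with exponent $\alpha<1$, then $\operatorname{Var}(A)\le Cn^{d-\alpha}$, and the cost is $M^{1+(1-\alpha)/d+o(1)}$.

## 5 Convolutions between Hyperplanes

We begin the proof of Theorem 4.2 with constant coefficients. Let $P$ be a power of two. On the discrete torus $(\mathbb Z/P\mathbb Z)^d$ we consider *convolutions* and their *symbols*,
$$
(Tw)(x)=\sum_{|\gamma|_\infty\le\rho}t(\gamma)w(x+\gamma),\qquad \hat T(\theta)=\sum_\gamma t(\gamma)e^{\mathrm i\gamma\cdot\theta},
$$
and we put $\|T\|_*=\sum\|t(\gamma)\|$. A matrix or convolution $T$ has *shift* $\sigma>0$ if $T-\sigma I$ is skew–Hermitian. Then $\|T^{-1}\|\le1/\sigma$. For a convolution, the same bound holds for $\hat T(\theta)^{-1}$ at all *frequencies* $\theta\in\frac{2\pi}P\{0,\dots,P-1\}^d$.

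A *hyperplane* of the torus is a set on which one coordinate is fixed. The following lemma moves information from one hyperplane to another without visiting the volume between them.

**Lemma 5.1.** Let $T,W$ be convolutions, where $T$ has shift $\sigma$. Let $\Lambda\ge2$ be a bound for $\|T\|_*$, $\|W\|_*$ and $1/\sigma$. Let $0\le\nu<k$ and $0<\delta<1$. If $s$ is supported on a hyperplane, then the values of $(T^{-1}W)^\nu T^{-1}s$ on any given hyperplane can be computed with error at most $\delta\|s\|$ in
$$
CP^{d-1}\big(k\log(P\Lambda/\delta)\big)^C
$$
operations.

**Proof:** The operator has the symbol $\varphi=(\hat T^{-1}\hat W)^\nu\hat T^{-1}$. We may assume that $s$ is supported on $\{x_1=0\}$. Then its discrete Fourier transform $\hat s$ depends only on $\theta'=(\theta_2,\dots,\theta_d)$, and an FFT in $d-1$ variables provides it.

*Approximation along lines.* Fix $\theta'$ and put $\zeta=e^{\mathrm i\theta_1}$. The function $q(\zeta)=\zeta^{m\rho}\det\hat T(\theta_1,\theta')$ is a polynomial of degree at most $n_q=2m\rho$. At each frequency it has modulus at least $\Lambda^{-m}$.

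Bisect $[0,2\pi)$ recursively. For an interval $I$ with left endpoint $\theta_I$ and length $|I|$, let $q_j$ be the Taylor coefficients of $q$ at $e^{\mathrm i\theta_I}$. Accept $I$ if it contains only one frequency, or if
$$
|I|\le\tfrac14\qquad\text{and}\qquad\sum_{j\ge1}|q_j|\,(4|I|)^j\le\tfrac12|q_0|. \tag{13}
$$
If all zeros of $q$ have distance at least $10n_q|I|$ from $e^{\mathrm i\theta_I}$, factorization of $q$ bounds the sum by $(e^{0.4}-1)|q_0|<|q_0|/2$. Hence only boundedly many intervals of each length are rejected, and the process ends with $\mathcal O(\log 2P)$ intervals.

Suppose (13) holds, and let $\theta_1$ be complex with $|\theta_1-\theta_I|\le2|I|$. Then $|\zeta-e^{\mathrm i\theta_I}|\le4|I|$, and thus $|q(\zeta)|\ge\Lambda^{-m}/2$. By Cramer's rule, $\varphi(\cdot,\theta')$ is holomorphic on this disc and bounded by $\Lambda^{Ck}$. Its Taylor polynomial of degree $Ck\log(\Lambda/\delta)$ therefore has error at most $\delta$ on $I$. Truncated power series arithmetic provides this polynomial at a cost polynomial in the degree. On intervals with one frequency we use the exact value.

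We do this for all $P^{d-1}$ values of $\theta'$ and obtain a piecewise polynomial symbol $\tilde\varphi$. By Plancherel's identity, replacing $\varphi$ by $\tilde\varphi$ causes an error of at most $\delta\|s\|$. It remains to apply $\tilde\varphi$.

*Parallel target.* For the hyperplane $\{x_1=a\}$ we need $\sum_{\theta_1}e^{\mathrm ia\theta_1}\tilde\varphi(\theta_1,\theta')$ for each $\theta'$. Tabulate the moments $\sum_{\theta_1\in I}e^{\mathrm ia\theta_1}(\theta_1-\theta_I)^j$ once, for all dyadic intervals $I$ and all $j$ up to the degree. This is affordable because $d\ge2$. Each required sum is a combination of the moments of $\mathcal O(\log 2P)$ intervals. We multiply by $\hat s(\theta')$ and apply an inverse FFT in $\theta'$.

*Perpendicular target.* After translation and relabeling, the target is $\{x_2=0\}$. For each $\theta''=(\theta_3,\dots,\theta_d)$ we need
$$
\sum_{\theta_2}\tilde\varphi(\theta_1,\theta_2,\theta'')\,\hat s(\theta_2,\theta'')
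$$
at all $P$ frequencies $\theta_1$. Each of the $P$ summands consists of $\mathcal O(\log 2P)$ polynomials in $\theta_1$ on dyadic intervals. Add all polynomials that belong to the same interval. Then, for each $\theta_1$, evaluate and add the polynomials of the $1+\log_2P$ dyadic intervals that contain it. An inverse FFT in $(\theta_1,\theta'')$ gives the result. Both cases stay within the stated cost. ∎

## 6 Iteration on Skeletons

For a dyadic cube $Q$, let $\partial_rQ$ be the set of its points within maximum–norm distance $r$ of $\mathbb Z^d\setminus Q$. The *core* of $Q$ is $Q^\circ=Q\setminus\partial_\rho Q$. A partition $\mathcal P$ of $X$ into dyadic cubes has the *skeleton* and the *surface*
$$
\Sigma(\mathcal P)=\bigcup_{Q\in\mathcal P}\partial_{2\rho}Q,\qquad |\mathcal P|=\sum_{Q\in\mathcal P}b_Q^{d-1}.
$$
The skeleton has at most $C|\mathcal P|$ points. Splitting a cube $Q$ increases the surface by exactly $b_Q^{d-1}$.

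We embed each $Q$ into a torus of its own, whose period is the least power of two that is at least $b_Q+2\rho$. Let $T$ be a stencil matrix that is constant on $Q$. Its blocks within $Q\times Q$ define a convolution $T_Q$ on that torus, with zero coefficients for offsets that do not occur in $Q$. We have $\|T_Q\|_*\le\|T\|_*$, and $T_Q$ inherits the shift of $T$, if there is one. If $u$ on $X$ and $w$ on the torus agree on $Q$, then
$$
Tu=T_Qw\quad\text{on }Q^\circ. \tag{14}
$$

This yields a Green formula. Let $T$ have a shift, and let $Tz=0$ on $Q^\circ$. Then $T_Q(1_Qz)$ vanishes on $Q^\circ$ by (14), and its other values involve $z$ only on $\partial_{2\rho}Q$. Hence
$$
1_Qz=T_Q^{-1}E_Qz,\qquad\text{where }E_Qz:=(1-1_{Q^\circ})\,T_Q(1_{\partial_{2\rho}Q}\,z). \tag{15}
$$
The *equivalent source* $E_Qz$ is supported on boundedly many hyperplanes, and $\|E_Q\|\le\|T\|_*$.

**Definition 6.1.** A *$\delta$–solver* for $(T,\mathcal P)$ takes any $f$ supported on $\Sigma(\mathcal P)$ and returns the values of $T^{-1}f$ on $\Sigma(\mathcal P)$, with error at most $\delta\|f\|$.

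**Lemma 6.2.** Let $T,T'$ be stencil matrices with shifts $\sigma,\sigma'$, both constant on each cube of a partition $\mathcal P'$. Let $\mathcal P$ arise from $\mathcal P'$ by splitting some cubes, possibly none, once. Assume
$$
\|T'-T\|_*\le\eta\,\sigma'\quad\text{with }0\le\eta\le1 .
$$
Let $k\ge1$, let $\Lambda\ge2$ be a bound for $k$, $\|T'\|_*$, $1/\sigma$ and $1/\sigma'$, and let $0<\delta\le\Lambda^{-16}$. Then there is a $(\Lambda\eta^k+\Lambda^{16}\delta)$–solver for $(T,\mathcal P)$ that uses $k$ calls of a $\delta$–solver for $(T',\mathcal P')$ and
$$
C|\mathcal P'|\big(k\log(n\Lambda/\delta)\big)^C
$$
further operations.

**Proof:** Put $W=T'-T$, and assume $\|f\|=1$. The iteration $u\mapsto T'^{-1}(f+Wu)$ has the fixed point $T^{-1}f$ and Lipschitz constant at most $\eta$. Its iterates fill the whole grid, so we shall only represent them implicitly.

We work with families $w=(w_Q)_{Q\in\mathcal P'}$ of functions on the tori, normed by $\|w\|^2=\sum\|w_Q\|^2$. We write $[w]=\sum1_Qw_Q$ for the assembled function on $X$. Conversely, a function $z$ on $X$ is regarded as the family $(1_Qz)$. On families, $G$, $W$ and $E$ act cube by cube as $(T'_Q)^{-1}$, as $W_Q$, and as the operator $E_Q$ belonging to $T'$. Note that $\|GW\|\le\eta\le1$.

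*The iteration.* Start from $w^0=0$. For $l=0,\dots,k-1$, define
$$
\begin{aligned}
y^l&=G(f+Ww^l), & g^l&=f+W[w^l]-T'[y^l], & z^l&=T'^{-1}g^l,\\
s^l&=E\tilde z^l, & w^{l+1}&=y^l+Gs^l .
\end{aligned}
$$
Here $\tilde z^l$ is an approximation of $z^l$ on $\Sigma(\mathcal P')$, to be described now. Only the sources $s^l$ are stored. They determine the families through
$$
w^l=\sum_{\nu<l}(GW)^{l-1-\nu}G(f+s^\nu),\qquad y^l=Gf+\sum_{\nu<l}(GW)^{l-\nu}G(f+s^\nu). \tag{16}
$$
In each torus, these sources and the points of both skeletons lie on boundedly many hyperplanes. By Lemma 5.1, each term of (16) can be evaluated on the skeletons with error at most $\delta$ times the norm of its source.

By (14), $g^l$ vanishes on all cores. Its other values need $[w^l]$ and $[y^l]$ only on $\Sigma(\mathcal P')$. We thus obtain an approximation $\tilde g^l$ supported on $\Sigma(\mathcal P')$, and one call of the given solver turns it into $\tilde z^l$. The output is $[w^k]$ on $\Sigma(\mathcal P)$, evaluated by (16). There are $\mathcal O(k^2)$ applications of Lemma 5.1 per cube, which gives the stated cost.

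*The error.* Put $e^l=GE(\tilde z^l-z^l)$ and $u^l=[w^l]$. Since $T'z^l=0$ on the cores, (15) gives $w^{l+1}=y^l+z^l+e^l$. The definition of $g^l$ then shows
$$
u^{l+1}=T'^{-1}(f+Wu^l)+[e^l]. \tag{17}
$$
We prove $\|e^l\|\le\Lambda^{14}\delta$ by induction. Assume this for all $\nu<l$, so that $\|e^\nu\|\le1$. Outside the cubes, $w^{\nu+1}$ agrees with $y^\nu+e^\nu$. Together with (17) this gives
$$
\|u^{\nu+1}\|\le\|u^\nu\|+\Lambda+1,\qquad \|w^{\nu+1}\|\le\|u^{\nu+1}\|+\|w^\nu\|+\Lambda+1 .
$$
Since $k\le\Lambda$, we get
$$
\|u^\nu\|\le2\Lambda^2,\qquad\|w^\nu\|\le3\Lambda^3,\qquad\|y^\nu\|\le4\Lambda^3\qquad\text{for }\nu\le l .
$$
From $Gs^\nu=w^{\nu+1}-y^\nu$ we obtain $\|f+s^\nu\|\le8\Lambda^4$ for $\nu<l$. Thus both sums in (16) are evaluated with error at most $8\Lambda^5\delta$. As $\|W\|_*\le\sigma'\le\Lambda$, we have $\|g^l\|\le8\Lambda^4$ and $\|\tilde g^l-g^l\|\le16\Lambda^6\delta\le1$. On the skeleton it follows that
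$$
\|\tilde z^l-z^l\|\le\delta(8\Lambda^4+1)+16\Lambda^7\delta\le18\Lambda^7\delta .
$$
Hence $\|e^l\|\le18\Lambda^9\delta\le\Lambda^{14}\delta$, which completes the induction.

Now (17) yields $\|u^k-T^{-1}f\|\le\Lambda\eta^k+\Lambda^{15}\delta$. The final evaluation adds at most $8\Lambda^5\delta$, and the total is at most $\Lambda\eta^k+\Lambda^{16}\delta$. ∎

The lemma will be used in two ways. With $\mathcal P=\mathcal P'$, it changes the matrix at the price of $k$ calls. With $T=T'$, $\eta=0$ and $k=1$, it refines the partition at the price of a single call.

## 7 Solving Discretized Problems

**Proof of Theorem 4.2:** The matrix
$$
Z=\begin{pmatrix}0&A\\-A^*&0\end{pmatrix}
$$
is a skew–Hermitian stencil matrix with blocks of size $2m$. It satisfies $\|Z\|_*\le2$ and $\operatorname{osc}_QZ\le\operatorname{osc}_QA$. Put
$$
K=\exp\sqrt{\ell\log\ell},\qquad\sigma_j=K^j/\kappa ,
$$
and let $J$ be the least index with $\sigma_{J-1}\ge4$. Then
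$$
\ell\le K\le e^\ell,\qquad\sigma_J\le4K^2,\qquad J\le2+\sqrt{\ell/\log\ell}. \tag{18}
$$

*Freezing the coefficients.* In each dyadic cube $Q$, select for every occurring offset $\gamma$ one pair $(x,x+\gamma)$ of points of $Q$, using the reversed pair for $-\gamma$. To *freeze* $Z$ on $Q$ means to replace each block within $Q\times Q$ by the block of the selected pair with the same offset. This preserves skew–Hermitian symmetry and does not increase $\|\cdot\|_*$. Let $\Delta_Q\le\operatorname{osc}_QA$ be the largest norm of a change of a block. All $\Delta_Q$ can be found in $\mathcal O(n^d\log 2n)$ operations.

For $0<j<J$, construct $\mathcal P_j$ from $\{X\}$ by splitting cubes as long as
$$
\Delta_Q>\tau_j:=\frac{\sigma_{j-1}}{4(2\rho+1)^d},
$$
and obtain $Z_j$ by freezing $Z$ on all cubes of $\mathcal P_j$. Then $\|Z_j-Z\|_*\le\sigma_{j-1}/4$. At the two ends, take $Z_0=Z$ with the partition $\mathcal P_0$ into single points, and $Z_J=0$ with $\mathcal P_J=\{X\}$.

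Each $\mathcal P_j$ refines $\mathcal P_{j+1}$. We have $\|Z_{j+1}-Z_j\|_*\le\sigma_j/2$ for all $j<J$, where the case $j=J-1$ uses $\sigma_{J-1}\ge4$. Put $T_j=\sigma_jI+Z_j$. Then $T_j$ and $T_{j+1}$ are constant on the cubes of $\mathcal P_j$, and
$$
\|T_{j+1}-T_j\|_*\le\sigma_{j+1}-\frac{\sigma_j}2=\Big(1-\frac1{2K}\Big)\sigma_{j+1}. \tag{19}
$$
Every cube that was split in forming $\mathcal P_j$ has $\operatorname{osc}_QA>\tau_j$. Hence $|\mathcal P_j|\le n^{d-1}+\operatorname{Var}(A)/\tau_j$ for $0<j<J$. With (18) this gives
$$
|\mathcal P_0|=n^d,\qquad|\mathcal P_j|\le CK^2\operatorname{Var}(A)/\sigma_j\quad\text{for }1\le j\le J. \tag{20}
$$

*A chain of solvers.* We reduce $(T_j,\mathcal P_j)$ to $(T_{j+1},\mathcal P_j)$ by Lemma 6.2, with $k$ calls and with $\eta=1-1/(2K)$ from (19). The partition $\mathcal P_j$ is reached from $\mathcal P_{j+1}$ in at most $\log_2n$ rounds of splitting. We can therefore reduce $(T_{j+1},\mathcal P_j)$ to $(T_{j+1},\mathcal P_{j+1})$ by that many applications of the lemma, with one call each. The resulting chain has $r_0\le C\ell^2$ links. It ends at $T_J=\sigma_JI$, which is inverted exactly by a division.

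For a large constant $c_1$, set
$$
\Lambda=e^{c_1\ell},\qquad\delta_r=\Lambda^{-1}(2\Lambda^{16})^{-r},\qquad k=\big\lceil2K\log(2\Lambda/\delta_{r_0})\big\rceil\le Cc_1K\ell^3 .
$$
If $c_1$ is large enough, $\Lambda$ bounds $k$, $\kappa$ and all $\|T_j\|_*$. We have $\Lambda\eta^k\le\delta_{r_0}/2$ and $\Lambda^{16}\delta_{r+1}=\delta_r/2$. By Lemma 6.2, a $\delta_{r+1}$–solver at position $r+1$ of the chain thus gives a $\delta_r$–solver at position $r$. At position $0$ the skeleton is all of $X$. We can therefore apply $T_0^{-1}$ to any vector, with error at most $\Lambda^{-1}$ times the norm of that vector.

*The cost of one application.* Each link between levels $j$ and $j+1$ is executed at most $k^{j+1}$ times. Apart from its calls, it costs at most $|\mathcal P_j|K^C$ operations, since $k$ and $\log(n\Lambda/\delta_{r_0})$ are bounded by powers of $K$. By (18),
$$
k^j\le K^j(C\ell^3)^J\le\kappa\,\sigma_jK^C .
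$$
The factor $\sigma_j$ cancels against (20). Level $0$ thus costs at most $n^dK^C$, and every other level, including the last one, at most $\kappa\operatorname{Var}(A)K^C$. Building all matrices, partitions and lists of skeleton points costs at most $n^dK^C$. The total is at most $(n^d+\kappa\operatorname{Var}(A))K^C$.

*Removing the last shift.* The second component of $T_0^{-1}(g,0)$ is $(\sigma_0^2+A^*A)^{-1}A^*g$. We can therefore perform iterated Tikhonov regularization,
$$
c^0=0,\qquad c^{l+1}=c^l+(\sigma_0^2+A^*A)^{-1}A^*(f-Ac^l)+e^l,
$$
with errors $\|e^l\|\le\Lambda^{-1}\|f-Ac^l\|$. Since $A^*f=A^*AA^+f$,
$$
c^{l+1}-A^+f=\sigma_0^2(\sigma_0^2+A^*A)^{-1}(c^l-A^+f)+e^l .
$$
The matrix on the right has norm at most $1$. It has norm at most $1/2$ on the invariant subspace $(\ker A)^\perp$, which contains $A^+f$. Hence
$$
\|c^l-A^+f\|\le2^{-l}\kappa\|f\|+\sum_{\nu<l}\|e^\nu\| .
$$
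As long as this is at most $2\kappa\|f\|$, we have $\|e^l\|\le3\kappa\Lambda^{-1}\|f\|$. We may assume $\Lambda\ge12\ell\kappa/\varepsilon$. By induction, the sum then stays below $\varepsilon\|f\|/2$ for $l\le2\ell$. After $\lceil\log_2(2\kappa/\varepsilon)\rceil\le2\ell$ steps, the error is at most $\varepsilon\|f\|$. ∎

## 8 Nonlinear Problems

We now consider real systems
$$
F(\xi,u,\nabla u)=0\ \text{ in }\overline\Omega,\qquad F_i(\xi,u)=0\ \text{ on }\Gamma_i, \tag{21}
$$
with finitely many compact sets $\Gamma_i\subseteq\Gamma$. The functions $F,F_i$ and their first derivatives with respect to $u$ and $\nabla u$ are assumed to be locally Lipschitz in all arguments. Testing will be *strong*, that is, by point evaluation, so that no integrals are needed.

Divide each cell into $q^d$ closed subcubes $\omega'$, where $q$ is a fixed multiple of $4$. On each $\omega'$, trial functions are polynomials of degree at most $p+d$. In every nonempty set $S=\omega'\cap\overline\Omega$ or $S=\omega'\cap\Gamma_i$, choose boundedly many *test points* $\xi_l$ such that all these polynomials satisfy
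$$
\max_S|\pi|\le C\max_l|\pi(\xi_l)|. \tag{22}
$$
This is possible with $C$ depending only on $p$ and $d$. Indeed, points that maximize the Vandermonde determinant of a basis of the restrictions to $S$ have Lagrange functions bounded by one. For all $\omega'\subset\Omega$ we use translates of one pattern. The test points in the subcubes that meet $\Gamma$ serve as the input describing the geometry.

Let $\Phi(v)$ be the vector of the $\mathcal O(M)$ residuals
$$
h^{d/2}F\big(\xi_l,v(\xi_l),\nabla v(\xi_l)\big),\qquad h^{d/2-1}F_i\big(\xi_l,v(\xi_l)\big),
$$
where gradients are taken within the subcube in question.

**Theorem 8.1.** Let $u^*$ solve (21) and be the restriction of a $C^s$ function, for an integer $s>3+d/2$. Let $p\ge s-1$, and let the linearization of (21) at $u^*$ be well–posed. Then there are $q$, $h_0$ and $\eta_0>0$ with the following property. For all $h\le h_0$, starting from any continuous $u^0$ with $\|u^0-u^*\|_\infty\le\eta_0$, one can compute $\tilde u\in U_M$ with
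$$
\|u^*-\tilde u\|_\Omega\le Ch^{s-1}.
$$
The operation count is (2), and there are $\mathcal O(M\log M)$ evaluations of $F$, the $F_i$ and their derivatives.

**Proof:** Let $D=(L,B)$ be the linearization. Its coefficients are Lipschitz on $\overline\Omega$ and on each $\Gamma_i$.

*Stability of the tests.* Let $v\in U_M$, and let $c_S$ be the part of its coefficient vector that affects the cell containing $S$. Freeze the coefficients at a point of $S$. By the local form of (7), $Lv$ differs on $S$ from a polynomial by at most $Cq^{-1}h^{-d/2}\|c_S\|$. So (22) gives
$$
\max_S|Lv|\le C\max_l|Lv(\xi_l)|+Cq^{-1}h^{-d/2}\|c_S\| .
$$
The same holds for the boundary operator on $S\subseteq\Gamma_i$, with an additional factor $h$ in the last term. We square, integrate over $S$, and sum. Since each cell contains boundary measure at most $Ch^{d-1}$, we get
$$
\|Dv\|_V\le C\|\Phi'(u^*)v\|+Cq^{-1}\|v\|_\Omega ,
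$$
with $C$ independent of $q$ and $h$. By (9), a sufficiently large fixed $q$ ensures
$$
\|v\|_\Omega\le C\|\Phi'(u^*)v\|\quad\text{for all }v\in U_M. \tag{23}
$$
The matrix of $h\Phi'(u^*)$ is a bounded stencil matrix. Its test pattern is the same in all regular cells, so the proof of (12) applies to it.

*A neighborhood of the solution.* Define $I_hu\in U_M$ by letting each $v_y$ interpolate $u$ at a fixed unisolvent pattern in the inner cell $\omega_y$. By Taylor's formula, $v^*=I_hu^*$ satisfies
$$
\|v^*-u^*\|_\infty+h\|\nabla(v^*-u^*)\|_\infty\le Ch^s,\qquad\text{and hence}\qquad\|\Phi(v^*)\|\le Ch^{s-1}.
$$
Choose $t$ with $2+d/2<t<s-1$, and let $\mathcal B_h$ be the ball $\|w-v^*\|_\Omega\le h^t$ in $U_M$. By (7), the values and gradients of any $w\in\mathcal B_h$ differ from those of $u^*$ by at most $Ch^{t-1-d/2}$. Therefore
$$
\|(\Phi'(w)-\Phi'(u^*))v\|\le Ch^{t-2-d/2}\|v\|_\Omega\quad\text{for all }v\in U_M. \tag{24}
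$$
For small $h$, (23) thus holds for $\Phi'(w)$ as well.

Moreover, the entries of $h\Phi'(w)$ and $h\Phi'(u^*)$ differ by $\mathcal O(h)$. The sum of $b_Q^{d-1}$ over all dyadic cubes is at most $2n^d$, so the variation changes by $\mathcal O(n^{d-1})$. Theorem 4.2 therefore applies $\Phi'(w)^+$, with error $\mathcal O(h^s)$ on bounded vectors, at the cost (2).

*The iteration.* Given $v^0\in\mathcal B_h$, perform the simplified Gauss–Newton steps
$$
v^{l+1}=v^l-\Phi'(v^0)^+\Phi(v^l)
$$
with this accuracy. The map $\Phi$ is bounded on $\mathcal B_h$, and $\Phi'(v^0)^+$ is a uniformly bounded left inverse. Up to the error of the solver,
$$
v^{l+1}-v^*=\Phi'(v^0)^+\Big(\Phi'(v^0)(v^l-v^*)-\big(\Phi(v^l)-\Phi(v^*)\big)-\Phi(v^*)\Big).
$$
If $v^l\in\mathcal B_h$ and $h$ is small, (24) and the mean value theorem give
$$
\|v^{l+1}-v^*\|_\Omega\le\tfrac12\|v^l-v^*\|_\Omega+Ch^{s-1}.
$$
Since $t<s-1$, the iterates stay in $\mathcal B_h$. After $\mathcal O(\log n)$ steps we have $\tilde u$ with $\|\tilde u-v^*\|_\Omega\le Ch^{s-1}$, and this is the asserted accuracy.

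*Starting values.* The map $I_{h/2}$ is uniformly bounded from $L_\infty$ to $L_2$ on continuous functions. By scaling, it is also uniformly $L_2$–bounded on $U_M$. Thus
$$
\|I_{h/2}\tilde u-I_{h/2}u^*\|_\Omega\le C\|\tilde u-v^*\|_\Omega+C\|v^*-u^*\|_\infty\le Ch^{s-1},
$$
and $I_{h/2}\tilde u\in\mathcal B_{h/2}$ for small $h$. Fix a dyadic $h_0$ such that all smallness conditions hold for $h\le h_0$. Then fix $\eta_0$ such that $I_{h_0}u^0\in\mathcal B_{h_0}$. We start there and halve the cell size repeatedly. The costs of the stages are bounded by a geometric series. ∎

## 9 Examples

### 9.1 Symmetric Positive Systems

Let $a_1,\dots,a_d$ be Hermitian and Lipschitz. Let $\nu$ be the outer normal, and assume with Friedrichs [8] that
$$
a_0+a_0^*-\sum_j\partial_ja_j\ge2c_0I\ \text{ in }\Omega,\qquad\beta+\beta^*\le2\sum_j\nu_ja_j\ \text{ on }\Gamma
$$
for some $c_0>0$. Integration by parts gives
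$$
2\operatorname{Re}(Lu,u)_\Omega\ge2c_0\|u\|_\Omega^2-\|Bu\|_\Gamma\|u\|_\Gamma ,
$$
which implies (3). Theorem 3.1 therefore covers all these systems, on any Lipschitz domain and with merely bounded $a_0$ and $\beta$.

The class includes Friedrichs' formulation of the Tricomi equation, which changes its type inside the domain. It also includes damped transport with closed streamlines, and damped symmetric hyperbolic systems in steady state. In general these problems are not elliptic and admit no direction of marching. Theorem 8.1 covers their nonlinear versions whenever the linearization at a sufficiently smooth solution satisfies the two inequalities above.

### 9.2 Time–Harmonic Waves

The theory is uniform in large parameters if the well–posedness inequality is. Consider
$$
\Delta\varphi+k^2\mu\varphi=f_\Omega\ \text{ in }\Omega,\qquad\partial_\nu\varphi-\mathrm ik\varphi=f_\Gamma\ \text{ on }\Gamma,
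$$
with a wave number $k\ge1$ and an admissible coefficient $\mu$. Assume that
$$
k\|\varphi\|_\Omega+\|\nabla\varphi\|_\Omega\le C\big(\|f_\Omega\|_\Omega+\|f_\Gamma\|_\Gamma\big)\quad\text{for all }\varphi\in H^2(\Omega), \tag{25}
$$
uniformly in $k$. This is the usual nontrapping estimate. Sufficient conditions on $\Omega$ and $\mu$ are given in [11].

The pair $(u,w)=(k\varphi,\nabla\varphi)$ solves a first–order system with
$$
L(u,w)=(\nabla u-kw,\ \operatorname{div}w+k\mu u,\ \operatorname{curl}w),\qquad B(u,w)=\nu\cdot w-\mathrm iu .
$$
We check that (3) holds uniformly in $k$. For arbitrary $(u,w)\in H^1$, put $E=\|L(u,w)\|_\Omega$ and $r=k^{-1}\nabla u-w$. By (5), $k\|\mathcal Rr\|_{H^1}+\|\mathcal Sr\|_{H^1}\le CE$. Extend $\mathcal Rr$ to $\mathbb R^d$ and mollify it at scale $1/k$ to get $\psi_1$. Then $\psi=\mathcal Rr-\psi_1$ and $z=\mathcal Sr+\nabla\psi_1$ satisfy
$$
r=\nabla\psi+z,\qquad k^2\|\psi\|_\Omega+k\|\psi\|_{H^1}+\|z\|_{H^1}\le CE .
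$$
The function $\varphi=u/k-\psi$ has $\nabla\varphi=w+z\in H^1$. Its data are
$$
f_\Omega=\operatorname{div}w+k\mu u+\operatorname{div}z-k^2\mu\psi,\qquad f_\Gamma=B(u,w)+\nu\cdot z+\mathrm ik\psi .
$$
Thus (25) gives $\|(u,w)\|_\Omega\le C(E+\|B(u,w)\|_\Gamma)$, as required.

Here $a_0$ is $k$ times an admissible matrix. By the observation at the end of Section 4, Theorem 3.1 holds with constants independent of $k$ whenever $kh\le1$. If the solution satisfies $\|(u,w)\|_{H^s}\le Ck^s$ for some $s\ge2$, then any fixed accuracy is reached with $h\approx k^{-s/(s-1)}$, in
$$
k^{\,ds/(s-1)+o(1)}
$$
operations. If this regularity holds for every $s$, the exponent can be brought arbitrarily close to $d$.

## References

1. Z. Ahmad, R. Chowdhury, R. Das, P. Ganapathi, A. Gregory, and Y. Zhu. Fast stencil computations using fast Fourier transforms. arXiv:2105.06676, 2021.
2. Y. Augenstein. Maxwell's equations are universal for sparse linear algebra. arXiv:2610.38913, 2026.
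3. K. Böhmer and R. Schaback. A nonlinear discretization theory for meshfree collocation methods applied to quasilinear elliptic equations. arXiv:1806.06731, 2018.
4. Z. Cai, T. A. Manteuffel, and S. F. McCormick. First–order system least squares for second–order partial differential equations: Part II. *SIAM J. Numer. Anal.* 34, 1997.
5. M. Costabel and A. McIntosh. On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains. *Math. Z.* 265, 2010. arXiv:0808.2614.
6. B. Engquist and L. Ying. Sweeping preconditioner for the Helmholtz equation: hierarchical matrix representation. *Comm. Pure Appl. Math.* 64, 2011.
7. Y. A. Erlangga, C. Vuik, and C. W. Oosterlee. On a class of preconditioners for solving the Helmholtz equation. *Appl. Numer. Math.* 50, 2004.
8. K. O. Friedrichs. Symmetric positive linear differential equations. *Comm. Pure Appl. Math.* 11, 1958.
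9. A. George. Nested dissection of a regular finite element mesh. *SIAM J. Numer. Anal.* 10, 1973.
10. A. Gillman and P. G. Martinsson. A fast solver for Poisson problems on infinite regular lattices. arXiv:1105.3505, 2011.
11. I. G. Graham, O. R. Pembery, and E. A. Spence. The Helmholtz equation in heterogeneous media: a priori bounds, well–posedness, and resonances. *J. Differential Equations* 266, 2019. arXiv:1801.08095.
12. L. Greengard and V. Rokhlin. A fast algorithm for particle simulations. *J. Comput. Phys.* 73, 1987.
13. M. Griebel and M. A. Schweitzer. A particle–partition of unity method for the solution of elliptic, parabolic, and hyperbolic PDEs. *SIAM J. Sci. Comput.* 22, 2000.
14. D. Krieg and M. Ullrich. Approximation of functions: optimal sampling and complexity. arXiv:2602.02066, 2026.
15. J. M. Melenk and I. Babuška. The partition of unity finite element method: basic theory and applications. *Comput. Methods Appl. Mech. Engrg.* 139, 1996.
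16. G. Osnabrugge, S. Leedumrongwatthanakun, and I. M. Vellekoop. A convergent Born series for solving the inhomogeneous Helmholtz equation in arbitrarily large media. arXiv:1601.05997, 2016.
17. V. S. Ryaben'kii. *Method of Difference Potentials and Its Applications.* Springer, 2002.
18. R. Schaback. All well–posed problems have uniformly stable and convergent discretizations. *Numer. Math.* 132, 2016. arXiv:1403.3600.
19. B. Sendov and V. A. Popov. *The Averaged Moduli of Smoothness.* Wiley, 1988.
20. B. S. Southworth, H. Al Daas, G. A. Wimmer, and E. Threlfall. Algebraic multigrid with overlapping Schwarz smoothers and local spectral coarse grids for least squares problems. arXiv:2601.04112, 2026.
21. D. A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM J. Matrix Anal. Appl.* 35, 2014.
22. T. Vettenburg and I. M. Vellekoop. A universal matrix–free split preconditioner for the fixed–point iterative solution of non–symmetric linear systems. arXiv:2207.14222, 2022.
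23. A. G. Werschulz. *The Computational Complexity of Differential and Integral Equations.* Oxford University Press, 1991.
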